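\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\sG{{}^*\!G}
\def\sR{{}^*\R}
\def\st{\operatorname{st}}
\def\Lip{\operatorname{Lip}}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title[Translation numbers in semihyperbolic groups]
{Finite-dimensional semihyperbolic groups are strongly translation discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a semihyperbolic group of finite rational cohomological
dimension, finite asymptotic dimension or finite asymptotic rank, the
translation number of an element agrees with the length of its shortest
conjugate up to a logarithmic factor. In particular, finite-dimensional
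biautomatic groups are strongly translation discrete. It follows that abelian
subgroups of these groups are finitely generated, and that their root, power
and proper power problems are solvable.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with the word length $|\cdot|$ of a finite generating set.
Gersten and Short~\cite{GS91} attached to each $g\in G$ its
\emph{translation number}
$$t(g)=\lim_{n\to\infty}\frac{|g^n|}{n}.$$
It is at most the length $\ell(g)$ of a shortest conjugate of $g$.
Following Kapovich~\cite{Kap97} and Conner~\cite{Con00}, we call $G$
\begin{enumerate}
\item \emph{translation separable} if $t(g)>0$ whenever $g$ has infinite order;
\item \emph{translation discrete} if these positive numbers are bounded away from $0$;
\item \emph{strongly translation discrete} if it is translation separable and,
for each $r$, only finitely many conjugacy classes satisfy $t(g)\le r$.
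\end{enumerate}

Biautomatic groups are translation separable~\cite{GS91}, and so are the more
general semihyperbolic groups of Alonso and Bridson~\cite{AB95}. These results
leave open whether such groups are translation discrete, and even whether their
abelian subgroups are finitely generated. Discreteness has been proved for many
particular classes: hyperbolic groups~\cite{Gro87}, several kinds of small
cancellation groups~\cite{Kap97}, Artin groups of finite type~\cite{Bes99} and
Garside groups~\cite{Lee07}. For Garside groups, E.-K.~Lee and
S.J.~Lee~\cite{LL07} showed further that the translation numbers with respect to
the simple elements are rational with bounded denominators, and Haettel~\cite{Hae}
proved an analogue for Helly graphs. The most general criterion known to us is
that of Abbott, Hagen, Petyt and Zalloum~\cite{AHPZ}. It uses barycentres, and it
covers hierarchically hyperbolic groups.

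All these proofs use structure beyond the fellow traveller property. That
property provides midpoints only with some Lipschitz constant, and the constants
multiply when one tries to average many points. Our main result shows that a
bound on dimension can replace the additional structure.

\par\medskip\noindent\textbf{Main Theorem}
(Theorem~\ref{thm:main} and Lemma~\ref{lem:rank})\ \
\emph{Let $G$ be a semihyperbolic group that has finite rational cohomological
dimension, finite asymptotic dimension or finite asymptotic rank. Then
$$\frac{\ell(g)}{\log\ell(g)}\le t(g)\le\ell(g)$$
for all $g$ outside finitely many conjugacy classes. In particular, $G$ is
strongly translation discrete.}
\par\medskip

The theorem applies to every biautomatic group that acts properly on a
finite-dimensional contractible complex. We know of no semihyperbolic group that
fails the hypothesis, but we are not able to remove it. Since the generating set
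is arbitrary, we make no assertion about rationality.

For the proof we consider points $x$ such that $d(x,g^kx)\le B|k|+s$ for all $k$.
Such points exist with $B$ comparable to $t(g)+1$ and $s$ very large, and the task
is to reduce $s$. A fixed point theorem in asymptotic cones (Section~3) halves
$s$, at the price of multiplying $B$ by a constant. In Section~4 we recover this
loss from the rigidity of Lipschitz cubes of maximal dimension.

Several ingredients are adapted from earlier work. Lemma~\ref{lem:apriori} makes
the centralizer argument of \cite{GS91,AB95} quantitative. Lemma~\ref{lem:rigid}
is an elementary relative of the rigidity of top-dimensional cycles studied by
Wenger~\cite{Wen11} and by Kleiner and Lang~\cite{KL20}. Lemma~\ref{lem:flat} is a
form of quantitative differentiation in the spirit of Dorronsoro~\cite{Dor85}.

In Section~5 we deduce that, for $G$ as in the Main Theorem, abelian subgroups are
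finitely generated and solvable subgroups are virtually abelian. We also solve the
root, power and proper power problems, which were treated for Garside groups in
\cite{Lee07,LL07}.

\section{Semihyperbolic groups}

\subsection{Bicombings and asymptotic cones}

Let $d$ be the left-invariant word metric, so that $\ell(g)=\min_x d(x,gx)$.
The group $G$ is \emph{semihyperbolic} if it has an equivariant, bounded,
quasi-geodesic bicombing; see \cite{AB95} or \cite[III.$\Gamma$.4]{BH99}. This gives
an integer $K\ge1$ and a map $\sigma\colon G\times G\times[0,\infty)\to G$ such that
\begin{enumerate}
\item[(B1)] $\sigma(x,y,0)=x$, and $\sigma(x,y,\theta)=y$ for $\theta\ge Kd(x,y)$;
\item[(B2)] $d(\sigma(x,y,\theta),\sigma(x',y',\theta'))\le
K\bigl(d(x,x')+d(y,y')+|\lfloor\theta\rfloor-\lfloor\theta'\rfloor|\bigr)$;
\item[(B3)] $\sigma(ax,ay,\theta)=a\sigma(x,y,\theta)$ for $a\in G$.
\end{enumerate}
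Hence each point $z=\sigma(x,y,\theta)$ satisfies
\begin{equation}\label{eq:disp}
d(x,z)\le K^2d(x,y),\qquad d(z,az)\le K\bigl(d(x,ax)+d(y,ay)\bigr).
\end{equation}
From now on $G$ is semihyperbolic. By~\cite{AB95}, its conjugacy problem is
solvable, its finitely generated abelian subgroups are undistorted, and its
polycyclic subgroups are virtually abelian. For $g\in G$ we put
$$P_g(B,s)=\{x\in G: d(x,g^kx)\le B|k|+s\ \text{ for all }k\in\Z\}.$$
This set is $g$-invariant, and if it is nonempty then $\ell(g)\le B+s$.

We work with the ultrapowers $\sG$ and $\sR$ for a nonprincipal ultrafilter on
$\mathbb N$, and use the usual language of internal sets and transfer. We write
$a\ll b$ if $a/b$ is infinitesimal, $a=O(b)$ if $a/b$ is finite, and $\st$ for the
standard part. An internal set of positive hyperintegers satisfies the induction
principle, and the maximum of a hyperfinite set of infinitesimals is infinitesimal.

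For $o\in\sG$ and infinite $r>0$, the \emph{asymptotic cone} $X=X(o,r)$ is the complete
metric space obtained from $\{x:d(o,x)=O(r)\}$ with the pseudometric $\st(d/r)$.
We write $\bar x$ for the class of $x$. Every $a\in\sG$ with $d(o,ao)=O(r)$ acts
isometrically on $X$. The map $\sigma$ induces a map on $X$ that commutes with these
isometries and satisfies (B1), (B2) without the integer parts, and~\eqref{eq:disp}.
A subset of $X$ is \emph{convex} if it is closed under $\sigma$.

We use the maximum norm on $\R^n$. Let $\Omega\subset\R^n$ be a cube. An internal map
$f\colon r\Omega\to\sG$ is \emph{coarsely Lipschitz} if
$d(f(u),f(u'))\le L(|u-u'|+1)$ for some finite $L$. If $o$ lies within $O(r)$ of its
image, then $f$ induces a Lipschitz map $\bar f\colon\Omega\to X$. Similarly, an internal
map $\Theta\colon\sG\to\sR^n$ with finite Lipschitz constant induces
$\bar\Theta\colon X\to\R^n$, where $\bar\Theta(\bar x)=\st((\Theta(x)-\Theta(o))/r)$.

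\begin{defn}
Let $\varphi\colon\Omega\to X$ be Lipschitz. A Lipschitz map $\Psi\colon X\to\R^n$
\emph{detects} $\varphi$ if the Jacobian $\det D(\Psi\varphi)$ is nonzero on a set of
positive measure. The \emph{rank} of $Z\subset X$ is the supremum of those $n$ for which
some Lipschitz map from an $n$-cube to $Z$ is detected, and is $0$ if there is no such $n$.
The \emph{rank} of $G$ is the supremum of the ranks of its cones.
\end{defn}

A convex set with more than one point has positive rank. We often use the
\emph{weak continuity} of Jacobians: if uniformly Lipschitz maps $\Omega\to\R^n$ converge
uniformly, then the integrals of their Jacobians over any measurable set converge
to that of the limit. This also holds for limits along the ultrafilter.

\subsection{Some results}

We begin with a very large, but effective, value of $s$. A quantity is called
\emph{elementary in $v$} if it is bounded by a fixed finite tower of exponentials in $v$.

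\begin{lem}\label{lem:apriori}
There is an elementary function $W(v)\ge v$ such that
$P_g\bigl(K^2(t(g)+1),W(\ell(g))\bigr)$ is nonempty for every $g\in G$.
\end{lem}

\begin{proof}
We may assume that $|g|=\ell(g)=v\ge1$. For a finite set $E\subset G$ with centralizer
$C(E)$, let
$$Y_E=\{y:|y^{-1}ay|\le2K|a|\text{ for all }a\in E\}.$$
The $C(E)$-orbit of $y\in Y_E$ is determined by the tuple $(y^{-1}ay)_{a\in E}$, and by
\eqref{eq:disp} the set $Y_E$ contains $\sigma(1,h,\theta)$ for $h\in C(E)$. Taking $E=\{g\}$,
we find that $C(g)$ is generated by elements of elementary length. Now let $E$ consist of
these generators and $g$. Then $H=C(E)$ is the centre of $C(g)$, and $g\in H$.

Join $y,y'\in Y_E$ by a directed edge when $d(y,y')\le Kv$, take the quotient by $H$,
and let $\Gamma$ be the component containing the image of $1$. This graph has elementary
size. Since $H$ is abelian, lifting loops defines a homomorphism $h$ from the integral
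$1$-cycles of $\Gamma$ to $H$. Each vertex has a lift at elementary distance from $1$.
Therefore $|h(c)|$ is elementary whenever the $\ell^1$-norm $\|c\|$ is. Also, if $\gamma$ is a
simple directed cycle whose edges have length at most $K$, then $|h(\gamma)^p|$ exceeds
$Kp\|\gamma\|$ by at most an elementary amount, for all $p\ge0$.

Choose $n\ge1$ with $|g^n|\le n(t(g)+1)$. The path $\sigma(1,g^n,\cdot)$ projects to a sum
$\sum a_\gamma\gamma$ of such cycles, with $a_\gamma\ge0$ and $\sum a_\gamma\|\gamma\|\le K|g^n|$.
Let $e$ be the image of the edge $(1,g)$. The ladders between the paths to $g^i$ and to
$g^{i+1}$ show that
$$ne=\sum a_\gamma\gamma+\sum b_qq,$$
where $q$ runs over the cycles with $\|q\|\le4$ and $h(q)=1$. For $k\ge0$, the cycle
$$ke-\sum\lfloor ka_\gamma/n\rfloor\gamma-\sum\lfloor kb_q/n\rfloor q$$
thus has elementary norm. Applying $h$, we see that $|g^k|$ exceeds $K^2(t(g)+1)k$ by at most
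an elementary amount.
\end{proof}

Next we recall how to \emph{straighten} simplices. Let $\Sigma$ be a finite simplicial
complex whose vertices have colours $0,\dots,n$, distinct on each simplex. Suppose that the
vertices are mapped to $\sG$ or to $X$, with adjacent vertices at distance at most $R$.
Consider a point with barycentric coordinates $\theta_i$, in a simplex whose vertex of colour
$i$ is mapped to $x_i$. Put $y_i=x_i$ for the first $i$ with $\theta_i>0$. After that, put
$y_i=y_{i-1}$ if $\theta_i=0$, and otherwise
$$y_i=\sigma\Bigl(y_{i-1},\,x_i,\ \frac{2K(K^2+1)^iR\,\theta_i}{\theta_0+\dots+\theta_i}\Bigr).$$
We send the point to $y_n$. Note that $y_i=x_i$ when $\theta_i\ge\theta_0+\dots+\theta_{i-1}$.
By induction on $n$, this extension is $CR$-Lipschitz on each simplex, up to an additive
error $C$ in the case of $\sG$. Here $C$ depends only on $K$ and $n$. The extension is
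equivariant, its restriction to a face depends only on the vertices of that face, and
$d(y_n,ay_n)\le C\max_id(x_i,ax_i)$ for all $a$.

\begin{lem}\label{lem:approx}
Let $\varphi\colon\Omega\to X(o,r)$ be $L$-Lipschitz, and let $c>0$ be less than the side of
$\Omega$. There are finitely many points $u_\alpha\in\Omega$ with the following property.
Any $x_\alpha\in\sG$ with $d(\bar x_\alpha,\varphi(u_\alpha))\le c$ can be straightened to a
coarsely Lipschitz map $f\colon r\Omega\to\sG$ such that
\begin{enumerate}
\item[(i)] $\Lip\bar f\le C(L+1)$ and $d(\bar f,\varphi)\le C(L+1)c$;
\item[(ii)] $f$ takes values in $P_g(CB,Cs)$ whenever all $x_\alpha$ lie in $P_g(B,s)$.
\end{enumerate}
Here $C$ depends only on $K$ and $\dim\Omega$. If $\Psi$ detects $\varphi$ and $c$ is small
enough, then $\Psi$ detects $\bar f$. In that case $\bar f$ is also detected by $\bar\Theta$
for some internal $\Theta$ with finite Lipschitz constant and $\sup|\Theta|=O(r)$.
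\end{lem}

\begin{proof}
Let the $u_\alpha$ be the vertices of the barycentric subdivision of a cubical grid of mesh
comparable to $c$. Then (i) and (ii) follow from the construction above, and the assertion
on $\Psi$ follows from weak continuity. On the compact set $\bar f(\Omega)$, each coordinate
$\Psi_i$ is a uniform limit of functions $\min_y(\Psi_i(y)+\Lip\Psi\cdot d(\cdot,y))$, where
$y$ runs over a finite net. Bounded truncations of these functions come from internal maps,
and weak continuity applies again.
\end{proof}

The \emph{asymptotic rank} of $G$ is the supremum of those $n$ for which a compact subset of
$\R^n$ of positive measure has a bi-Lipschitz embedding in a cone of $G$ \cite{Wen11,KL20}.

\begin{lem}\label{lem:rank}
The rank of $G$ is at most each of its asymptotic rank, its asymptotic dimension and its
rational cohomological dimension.
\end{lem}

\begin{proof}
Let $\Psi$ detect a map $\varphi$ on an $n$-cube $\Omega$. Then $\Psi\varphi$, and hence
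$\varphi$, is bi-Lipschitz on a compact set of positive measure \cite[3.2.2]{Fed69}. This
gives the first bound.

By Lemma~\ref{lem:approx} we may take $\varphi=\bar f$ and $\Psi=\bar\Theta$, with $\Theta$
being $1$-Lipschitz. Shrinking $\Omega$, we may assume that the Jacobian has nonzero integral.
Triangulate $r\Omega$ regularly with mesh about $1$. Let $V$ be the sum, over the
$n$-simplices, of the signed volumes spanned by the $\Theta f$-images of their vertices. By
weak continuity, $V/r^n$ is not infinitesimal. The $f$-images of the simplices have diameter
at most some finite $L$.

If $n$ exceeds the asymptotic dimension, take a uniformly bounded cover of $G$ such that a set
of diameter at most $L$ meets at most $n$ members. Choose a base point in each member, and
replace each value of $f$ by the base point of a member containing it. This does not change
$\bar f$. But now every simplex has two vertices with the same image, so $V=0$, a contradiction.

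Suppose that $n$ exceeds the rational cohomological dimension. Signed volume is a homogeneous
$n$-cocycle on $G$, with values in the module of bounded functions on the set of
$1$-Lipschitz maps $G\to\R^n$. It is therefore the coboundary of an equivariant cochain.
Tuples of diameter at most $L$ form finitely many orbits, so this cochain is bounded on them.
Hence $V=O(r^{n-1})$, again a contradiction.
\end{proof}

\emph{In the rest of the paper, $G$ is semihyperbolic of finite rank $\nu$.}

\begin{lem}\label{lem:dim}
A finite union $Y\subset X$ of Lipschitz images of simplices has covering dimension at most $\nu$.
\end{lem}

\begin{proof}
The compact set $Y$ has finite Hausdorff dimension, hence finite covering dimension $n$.
Assume $n\ge1$. Some continuous map $Y\to\R^n$ has a stable value \cite[Theorem VI.2]{HW41}.
Approximating it, we get a Lipschitz map $\Psi\colon X\to\R^n$ such that every continuous map
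close to $\Psi|_Y$ covers a ball.

Map $Y$ by $\alpha$ to the barycentrically subdivided nerve of a fine open cover of
multiplicity at most $n+1$. Map the nerve back to $X$ by straightening, and call this map
$\beta$. As the mesh tends to $0$, the map $\beta\alpha$ tends uniformly to the inclusion. So
the image of $\Psi\beta$ contains a ball. By the area formula, $\Psi$ detects $\beta$ on a
cube in some $n$-simplex.
\end{proof}

\section{Fixed points in asymptotic cones}

Let $\varphi\colon\Omega\to X$ and $\Psi\colon X\to\R^j$ be Lipschitz, with
$\dim\Omega=j\ge1$, and put $J=\det D(\Psi\varphi)$. We call $u_0$ a \emph{regular point} if it
is a Lebesgue point of $J$ with $J(u_0)\ne0$, and there are $a>0$ and a cube
$\Omega_0\subset\Omega$ centred at $u_0$ such that
\begin{equation}\label{eq:regular}
|\Psi\varphi(u)-\Psi\varphi(u_0)|\ge a|u-u_0|\qquad(u\in\Omega_0).
\end{equation}
Almost every point with $J\ne0$ is regular.

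\begin{lem}\label{lem:rigid}
Let $u_0$ be a regular point, and suppose that $\varphi$ takes values in a convex set $Z$ of
rank at most $j$. There is $\delta>0$, depending only on $K$, $a$, $\Lip\Psi$ and the side of
$\Omega_0$, with the following property. If $\varphi'\colon\Omega_0\to Z$ is Lipschitz and
$d(\varphi,\varphi')\le\delta$ on $\Omega_0$, then for every $\epsilon>0$ the Jacobian $J'$ of
$\Psi\varphi'$ is nonzero on a subset of positive measure of
$$\{u\in\Omega_0:d(\varphi'(u),\varphi(u_0))<\epsilon\}.$$
In particular, $\varphi(u_0)\in\varphi'(\Omega_0)$.
\end{lem}

\begin{proof}
Let $H(u,\theta)=\sigma(\varphi(u),\varphi'(u),\theta)$ on $\Omega_0\times[0,K\delta]$. This is
a Lipschitz homotopy in $Z$ from $\varphi$ to $\varphi'$. By \eqref{eq:disp} and
\eqref{eq:regular} we can choose $\delta$ so that $H(u,\theta)\ne\varphi(u_0)$ for
$u\in\partial\Omega_0$. For small $\epsilon$, the function
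$$\psi=\max\{0,\epsilon-d(\cdot,\varphi(u_0))\}$$
then vanishes on $H(\partial\Omega_0\times[0,K\delta])$. The map $(\psi,\Psi)$ does not detect
$H$, since $Z$ has rank at most $j$. So Stokes' formula gives
$$\int_{\Omega_0}(\psi\varphi')J'=\int_{\Omega_0}(\psi\varphi)J.$$
The function $\psi\varphi$ is at most $\epsilon$ and is supported within a constant times
$\epsilon$ of $u_0$. Its integral is at least a constant times $\epsilon^{j+1}$. As $u_0$ is a
Lebesgue point and $J(u_0)\neq0$, the right hand side is nonzero for all small $\epsilon$.
\end{proof}

\begin{thm}\label{thm:fixed}
Let $F$ be a nonempty hyperfinite subset of an internal abelian subgroup $H$ of $\sG$, with
$|FF^{-1}|\le2|F|$. Let $o\in\sG$ and let $r$ be infinite, with $d(o,ao)\le r$ for all $a\in F$.
Then the group
$$A=\{a\in H:|aF\setminus F|\ll|F|\}$$
fixes a point of $X=X(o,r)$.
\end{thm}

\begin{proof}
Since $A\subset FF^{-1}$, the group $A$ acts on $X$.

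\medskip\noindent\emph{Step 1. Some $A$-orbit is totally bounded.}
Put $n=2\nu+2$. For each $(a_0,\dots,a_n)\in F^{n+1}$, straighten the simplex with vertices
$a_io$, using $R=2r$. Its image in $X$ has dimension at most $\nu$ by Lemma~\ref{lem:dim}, so
it embeds in $\R^{2\nu+1}$. By the topological Radon theorem~\cite{BB79}, two disjoint faces
have intersecting images in $X$. Thus, in $\sG$, the closest pair of disjoint faces is at
distance $\ll r$.

The same pair of index sets $I,I'$ occurs for a non-infinitesimal proportion of the tuples.
Fix $i_0\in I'$. The data consisting of $a_i$ for $i\notin I'$ and of $a_ia_{i_0}^{-1}$ for
$i\in I'$ take at most $2^n|F|^n$ values, and together with $a_{i_0}$ they determine the tuple.
So there are two straight simplices $Q$ and $Q'$, within $O(r)$ of $o$, such that
$d(Q,aQ')\ll r$ for a non-infinitesimal proportion of the $a\in F$. The parameter simplices
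are compact. Hence there are points $p\in Q$ and $q\in Q'$ such that, for each standard
$\epsilon>0$, the set
$$F_\epsilon=\{a\in F:d(p,aq)\le\epsilon r\}$$
has non-infinitesimal density in $F$.

If $b,b'\in A$ and $bF_\epsilon$ meets $b'F_\epsilon$, then $d(bq,b'q)\le2\epsilon r$, because
$H$ is abelian. Each $bF_\epsilon$ lies in $F$ up to a set of size $\ll|F|$. So the
$3\epsilon$-separated subsets of $A\bar q$ have bounded size.

\medskip\noindent\emph{Step 2. Passing to a compact group.}
Let $M$ be the separated completion of $A$ for the invariant pseudometric
$d(a\bar q,b\bar q)$. It is a compact metrizable abelian group. Let $Z$ be the set of $y\in X$
for which there is $C_y$ with $d(y,ay)\le C_y\,d(\bar q,a\bar q)$ for all $a\in A$. This set
contains $\bar q$, is $A$-invariant, and is convex by \eqref{eq:disp}. The action on $Z$ extends
to a continuous isometric action of $M$ commuting with $\sigma$. It suffices to find a fixed
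point of $M$ in $Z$.

\medskip\noindent\emph{Step 3. There is $x\in Z$ such that $M/M_x$ is a Lie group.}
Here $M_x$ is the stabilizer. Let $j$ be the rank of $Z$. If $j=0$, then $Z$ is a point.
Otherwise let $\Psi$ detect $\varphi\colon\Omega\to Z$, with $\dim\Omega=j$. There is a set $E$
of regular points, of positive measure, on which $J$ has constant sign and a single $\delta$
works in Lemma~\ref{lem:rigid}.

Take closed subgroups $M_k$ shrinking to the identity, with $M/M_k$ a Lie group. Let $\Psi_k$ be
the average of $\Psi|_Z$ over $M_k$. The maps $\Psi_k\varphi$ are uniformly Lipschitz and tend
uniformly to $\Psi\varphi$. So for large $k$ the Jacobian of $\Psi_k\varphi$ has nonzero integral
over $E$, and $M_k$ moves $\varphi(\Omega)$ by at most $\delta$. By the area formula, some
$u_0\in E$ lies in a finite fibre of $\Psi_k\varphi$.

Put $x=\varphi(u_0)$. Lemma~\ref{lem:rigid}, applied to $\varphi'=a\varphi$ for $a\in M_k$, shows
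that $M_kx\subset\varphi(\Omega)$. As $\Psi_k$ is constant on this orbit, the orbit is finite.
Hence $M/M_x$ is a Lie group.

\medskip\noindent\emph{Step 4. Conclusion.}
Choose such an $x$ so that $T=M/M_x$ has least dimension, and then fewest components. Let $Y$ be
the union of all straight $(\nu+1)$-simplices with vertices in $Mx$, for a fixed $R$. It is a
compact subset of $Z$ on which $T$ acts.

We claim that every subgroup $C\le T$ of prime order fixes a point of $Y$. The join of $\nu+2$
copies of $C$ is $\nu$-connected, and straightening maps it equivariantly into $Y$. The image has
dimension at most $\nu$ by Lemma~\ref{lem:dim}. If $C$ acted freely on this image, then a nerve
construction would map it equivariantly to a free $C$-complex of dimension at most $\nu$. But by
Dold's theorem~\cite{Dol83}, a $\nu$-connected $C$-space has no equivariant map to such a
complex. This proves the claim.

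If $T$ contains a circle, then fixed points of its subgroups of prime order accumulate at a fixed
point of the circle. This contradicts the choice of $x$. So $T$ is finite, and by the claim and
the choice of $x$ it is trivial.
\end{proof}

\begin{cor}\label{cor:finite}
Every finite abelian subgroup of $G$ is conjugate into a ball of fixed radius.
\end{cor}

\begin{proof}
Otherwise $\sG$ has a hyperfinite abelian subgroup $F$ for which
$r=\min_x\max_{a\in F}d(x,ax)$ is infinite. Theorem~\ref{thm:fixed} gives a point $y$ with
$\max_{a\in F}d(y,ay)\ll r$, a contradiction.
\end{proof}

\begin{cor}\label{cor:half}
There is $N\ge2$ such that, for all $g\in G$, $B\ge1$ and $s\ge NB$, every point of $P_g(B,s)$
lies within $Ns$ of $P_g(NB,s/2)$.
\end{cor}

\begin{proof}
Otherwise there is a counterexample $x\in P_g(B,s)$ in $\sG$ with $N$ infinite. Put
$n=\lfloor s/B\rfloor$, and apply Theorem~\ref{thm:fixed} to $F=\{1,g,\dots,g^n\}$, $o=x$ and
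$r=2s$. We get $y$ with $d(x,y)=O(s)$ and $d(y,g^ky)\ll s$ for all $|k|\ll n$. This includes all
$|k|\le k_0=\lceil s/(2NB)\rceil$. Hence, for every $k$,
$$d(y,g^ky)\le(|k|/k_0+1)s/2\le NB|k|+s/2,$$
a contradiction.
\end{proof}

\section{Translation numbers}

\begin{thm}\label{thm:main}
Let $G$ be a semihyperbolic group of finite rank. There is $v_0$ such that
$t(g)\ge\ell(g)/\log\ell(g)$ whenever $\ell(g)\ge v_0$. In particular, $G$ is strongly translation
discrete.
\end{thm}

The second assertion follows from the first, since $G$ is translation separable. The proof of the
first takes up this section. Suppose that it fails. Then there is $g\in\sG$ such that $v=\ell(g)$
is infinite and $t(g)<b=v/\log v$. By Corollary~\ref{cor:finite}, $g$ has infinite order in the
internal sense. We write $P=P_g$ and put
$$W=W(v),\qquad\lambda=\log\log v,\qquad m=\lfloor\log\lambda/\log N\rfloor.$$
Thus $m$ is infinite and $N^m\le\lambda$. We call $B$ \emph{moderate} if $b\le B\le b\lambda^k$ for
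some standard $k$. In this case $B\ll v$, so that
\begin{equation}\label{eq:floor}
P(B,s)\ne\emptyset\quad\Longrightarrow\quad s\ge v/2.
\end{equation}
We shall contradict this by finding a moderate $B$ with $P(B,1)\ne\emptyset$.

\begin{lem}\label{lem:deep}
If $B$ is moderate and $x\in P(B,s)$, then there is $y$ such that $d(x,y)\le2Ns$ and
$y\in P(N^iB,\,5N2^{-i}s)$ for all $0\le i\le m$.
\end{lem}

\begin{proof}
Corollary~\ref{cor:half} gives points $x_i\in P(N^iB,2^{-i}s)$, for $i\le m$, with $x_0=x$ and
$d(x_i,x_{i+1})\le N2^{-i}s$. Its hypothesis holds at each step by \eqref{eq:floor}. Take $y=x_m$,
which is within $2N2^{-i}s$ of $x_i$.
\end{proof}

We call a cone $X=X(o,r)$ \emph{admissible} if $v=O(r)$ and $r\le W^2$. Let $Z(X)$ be the set of its
points that have a representative in some $P(B,s)$ with $B$ moderate and $s\ll r$. This set is convex
by \eqref{eq:disp}. Let $j$ be the largest rank of $Z(X)$ over all admissible cones.

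We have $1\le j\le\nu$. Indeed, Lemma~\ref{lem:apriori} gives a point of $P(2K^2b,W)$. Its orbit
under $g$ is unbounded and has steps $\ll W^2$. So it gives two distinct points of $Z(X)$ in a cone
of scale $W^2$.

\begin{lem}\label{lem:start}
There are a moderate $B$ and an internal map $\Theta\colon\sG\to\sR^j$ with finite Lipschitz constant
such that
\begin{equation}\label{eq:slow}
\sup_x|\Theta(gx)-\Theta(x)|\ll B,
\end{equation}
and such that the following holds. For some $r\le W^2$, $s\le2^{-m}r$ and finite $C$, there is a
coarsely Lipschitz map $f\colon[-r,r]^j\to P(CB,Cs)$ for which $\bar\Theta$ detects $\bar f$.
\end{lem}

\begin{proof}
Take an admissible cone $X(o,r)$ and a detected map $\varphi\colon[-1,1]^j\to Z(X)$. Apply
Lemma~\ref{lem:approx} with $c$ small. The finitely many points $\varphi(u_\alpha)$ have
representatives in one set $P(B',s')$, with $B'$ moderate and $s'\ll r$. By Lemma~\ref{lem:deep} they
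also have representatives in $P(\lambda B',5Ns)$, where $s=2^{-m}s'$. Straightening these gives $f$
with values in $P(C\lambda B',Cs)$ for a finite $C$. We also get $\Theta_0$, with
$\sup|\Theta_0|=O(r)$, such that $\bar\Theta_0$ detects $\bar f$. Put
$$n=\lfloor r/(\lambda^2B')\rfloor,\qquad
\Theta(x)=\frac1n\sum_{k=0}^{n-1}\Theta_0(g^kx),\qquad B=\lambda^3B'.$$
Then $|\Theta(gx)-\Theta(x)|=O(r/n)=O(\lambda^2B')$, which gives \eqref{eq:slow}. For $k<n$, the
element $g^k$ moves the values of $f$ by $O(r/\lambda+s)\ll r$. So $\bar\Theta\bar f$ and
$\bar\Theta_0\bar f$ differ by a constant.
\end{proof}

We fix $B$ and $\Theta$ for the rest of the proof.

\begin{defn}
A \emph{sheet} is a triple $(f,r,s)$, where $s\ll r\le W^2$ and $f$ is a coarsely Lipschitz map from
$[-r,r]^j$ to $P(CB,Cs)$ for some finite $C$. Let $D$ be an infinite hyperinteger. The sheet is
\emph{flat of depth $D$} if $s\le2^{-2D}r$ and there is a standard invertible matrix $\Lambda$ with
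$$|\Theta f(u)-\Theta f(0)-\Lambda u|\ll|u|\qquad\text{whenever }2^{-2D}r\le|u|\le r.$$
\end{defn}

For a sheet we have $v=O(s)$ by \eqref{eq:floor}. So all cones with scale between $s$ and $r$ are
admissible.

\begin{lem}\label{lem:flat}
Let $(f,r,s)$ be a sheet with $s\le2^{-T}r$, where $T$ is infinite. Let $U\subset(-1,1)^j$ be an open
set on which the Jacobian of $\bar\Theta\bar f$ is not almost everywhere zero. Then there are $u_1$ with
$\st(u_1/r)\in U$, and $\rho\ll r$, such that $(f(u_1+\cdot),\rho,s)$ is flat of depth
$\lfloor\sqrt T\rfloor$.
\end{lem}

\begin{proof}
Choose an internal map $\phi\colon\sR^j\to\sR^j$ with finite Lipschitz constant, supported in
$[-2r,2r]^j$, and at finite distance from $\Theta f-\Theta f(0)$ on $[-r,r]^j$. Put
$D=\lfloor\sqrt T\rfloor$ and $r_i=2^{-4Di}r$ for $1\le i\le D/4$. Then $r_i\ge s$. Let $\phi_i$ be the
convolution of $\phi$ with a Gaussian of width $r_i$. We have $|\phi-\phi_i|=O(r_i)$, and the second
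derivatives of $\phi_i$ are $O(1/r_i)$.

The Fourier multipliers of these Gaussians are positive and increase with $i$. So Plancherel's theorem
gives
$$\sum_i\|\nabla\phi_{i+1}-\nabla\phi_i\|_2^2\le\|\nabla\phi\|_2^2=O(r^j).$$
The number of terms is infinite. Hence $\chi=\phi_{i+1}-\phi_i$ satisfies $\|\nabla\chi\|_2^2\ll r^j$ for
some $i$. By the Hardy--Littlewood inequality, the maximal function of $|\nabla\chi|$ is bounded by an
infinitesimal outside a set of measure $\ll r^j$.

Take a closed cube $V\subset U$ over which the Jacobian of $\bar\Theta\bar f$ has nonzero integral. By weak
continuity there is a standard $c>0$ such that $|\det\nabla\phi_i|\ge c$ on a subset of $rV$ of measure at
least $cr^j$. Choose $u_1$ in this subset and outside the exceptional set, and let
$\Lambda=\st\nabla\phi_i(u_1)$.

The map $\chi$ is Lipschitz, and $|\nabla\chi|$ has infinitesimal mean on every ball centred at $u_1$. By
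the Poincar\'e inequality, $|\chi(u_1+u)-\chi(u_1)|\ll|u|$ for all $u\ne0$. Now write
$\phi=\phi_i+\chi+(\phi-\phi_{i+1})$. We obtain
$$|\phi(u_1+u)-\phi(u_1)-\Lambda u|\ll|u|\qquad\text{whenever }r_{i+1}\ll|u|\ll r_i.$$
It remains to take $\rho=2^{-D}r_i$, for which $2^{-2D}\rho=2^Dr_{i+1}$.
\end{proof}

The next proposition halves $s$ without increasing $B$.

\begin{prop}\label{prop:base}
If $(f,r,s)$ is a flat sheet, then $P(B,s/2)$ has a point within $O(r)$ of $f(0)$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:approx} to $\bar f$ with $c$ small. As representatives of the points
$\bar f(u_\alpha)$, take those provided by Lemma~\ref{lem:deep}. We get a coarsely Lipschitz map $f'$ such
that $\bar\Theta$ detects $\bar f'$ and, for some finite $C$, every value of $f'$ lies in
\begin{equation}\label{eq:profile}
P(CN^iB,\,C2^{-i}s)\qquad\text{for all }0\le i\le m.
\end{equation}
Let $\phi$ be an internal map with finite Lipschitz constant at finite distance from $\Theta f'$. By weak
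continuity, on some subcube of $[-r,r]^j$ of side comparable to $r$, the mean of $\det\nabla\phi$ is not
infinitesimal. Subdividing, we find a cube with the same property and with side between $s$ and $2s$.

Restricted to this cube, $f'$ induces a map $\varphi$ to a cone $X$ of scale $s$, and $\bar\Theta$ detects
$\varphi$. By \eqref{eq:profile} with $i=m$, the map $\varphi$ takes values in $Z(X)$. Choose a regular point
$u_0$, with $\Omega_0$ and $\delta$ as in Lemma~\ref{lem:rigid}. Choose a standard $i$, and then a standard
$\eta>0$, such that $C(N^i\eta+2^{-i})\le\delta$. Put $k_0=\lfloor\eta s/B\rfloor$, which is infinite.

Let $0\le k\le k_0$. Then $g^k$ acts on $X$ and preserves $Z(X)$. It moves the values of $\varphi$ by at most
$\delta$, by \eqref{eq:profile}, and it preserves $\bar\Theta$, by \eqref{eq:slow}. Lemma~\ref{lem:rigid} gives
$\varphi(u_0)=g^k\varphi(u)$ for some $u\in\Omega_0$. Applying $\bar\Theta$ and using \eqref{eq:regular}, we get
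$u=u_0$. So $g^k$ fixes $\varphi(u_0)$.

Let $x$ represent $\varphi(u_0)$. Then $\max_{0\le k\le k_0}d(x,g^kx)=\epsilon s$ with $\epsilon$ infinitesimal.
Therefore $x\in P(\epsilon s/k_0,\epsilon s)\subset P(B,s/2)$.
\end{proof}

For a standard nondecreasing function $\Phi$ from the positive integers to themselves, consider the following
statement.
\begin{itemize}
\item[$(*_\Phi)$] For every flat sheet $(f,r,s)$ of depth $D$, the set $P(B,2^{-\Phi(D)}s)$ has a point within
$O(r)$ of $f(0)$.
\end{itemize}
Proposition~\ref{prop:base} is the case $\Phi=1$. Define $\Phi^+(D)=e_D$, where
$$e_0=0,\qquad e_{i+1}=e_i+\Phi\bigl(\lfloor\sqrt{D+e_i}\rfloor\bigr).$$

\begin{prop}\label{prop:step}
The statement $(*_\Phi)$ implies $(*_{\Phi^+})$.
\end{prop}

\begin{proof}
Let $(f,r,s)$ be flat of depth $D$, with matrix $\Lambda$ and with values in $Y_0=P(CB,Cs)$. Put $r_i=2^{-i}r$ and
$s_i=2^{-e_i}s$ for $0\le i\le D$, and put $Y_i=P(B,s_i)$ for $i\ge1$. For a small standard $c>0$, chosen below
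independently of $i$, we prove that
\begin{equation}\label{eq:near}
d(f(u),Y_i)\le cr_i\qquad\text{for all }|u|\le r_i.
\end{equation}
The case $i=D$ gives the proposition. The statement \eqref{eq:near} is internal and holds for $i=0$. So it
suffices to pass from $i$ to $i+1$, where $i<D$.

In the cone $X=X(f(0),r_i)$, the map $f$ induces $\varphi\colon[-1,1]^j\to Z(X)$, and $\bar\Theta\varphi=\Lambda$
by flatness. Thus every $u_0$ with $|u_0|\le1/2$ is regular, with $\Omega_0$ of side $1$. We can take $\delta$ in
Lemma~\ref{lem:rigid} to depend only on $K$, $\Lambda$ and $\Lip\Theta$.

By \eqref{eq:near}, we may apply Lemma~\ref{lem:approx} to $\varphi$ with all $x_\alpha$ in $Y_i$. This gives a
sheet $(f',r_i,s_i)$, and $\bar f'$ takes values in $Z(X)$. The Lipschitz constant of $\varphi$ is bounded
independently of $i$. So we can fix $c$, independently of $i$, such that $d(\bar f',\varphi)\le\delta$.

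Now let $|u|\le r_{i+1}$ and $u_0=\st(u/r_i)$. By Lemma~\ref{lem:rigid}, the Jacobian of $\bar\Theta\bar f'$ is not
almost everywhere zero on
$$U=\{w\in(-1,1)^j:d(\bar f'(w),\varphi(u_0))<c/4\}.$$
We have $s_i\le2^{-(D+e_i)}r_i$. So Lemma~\ref{lem:flat} gives a flat sheet $(f'(u_1+\cdot),\rho,s_i)$ of depth
$\lfloor\sqrt{D+e_i}\rfloor$, with $\st(u_1/r_i)\in U$ and $\rho\ll r_i$. By $(*_\Phi)$, the set $Y_{i+1}$ has a point
within $O(\rho)$ of $f'(u_1)$. This point lies within $cr_i/2=cr_{i+1}$ of $f(u)$, as required.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Put $\Phi_0=1$ and $\Phi_{k+1}=\Phi_k^+$. For large $D$, the recursion gives in turn
$$\Phi_1(D)=D,\qquad\Phi_2(D)\ge D^2/5,\qquad\Phi_3(D)\ge(7/6)^D.$$
In the recursion for $\Phi_4$, each of the $D$ steps replaces $y=D+e_i$ by at least $(7/6)^{\sqrt y-1}$. Hence
$\Phi_4$ eventually exceeds every elementary function. By Propositions~\ref{prop:base} and~\ref{prop:step}, the
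statement $(*_{\Phi_4})$ holds.

Lemmas~\ref{lem:start} and~\ref{lem:flat} provide a flat sheet of depth $D=\lfloor\sqrt m\rfloor$, with $s\le W^2$.
By the definition of $m$, the number $v$ is elementary in $D$. Hence so is $W^2$, and therefore
$2^{-\Phi_4(D)}s\le1$. Thus $P(B,1)\ne\emptyset$, which contradicts \eqref{eq:floor}.
\end{proof}

We do not know whether the logarithm in Theorem~\ref{thm:main} can be replaced by a constant.

\section{Some group-theoretic problems}

We continue to assume that $G$ is semihyperbolic of finite rank $\nu$. By Theorem~\ref{thm:main}, there is
$\epsilon>0$ such that $t(g)\ge\epsilon$ for all $g$ of infinite order. By Corollary~\ref{cor:finite}, the finite
abelian subgroups have bounded order. The first application follows a familiar pattern; compare \cite{Bes99,Con00}.

\begin{thm}
Every abelian subgroup of $G$ is finitely generated. Every solvable subgroup of $G$ is finitely generated and
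virtually abelian.
\end{thm}

\begin{proof}
Let $A\le G$ be abelian. Its torsion subgroup $T$ is finite, because the finite subgroups of $T$ have bounded order.
A subgroup $\Z^n$ of $G$ is undistorted, so it gives a bi-Lipschitz copy of $\R^n$ in a cone. The inverse of this
embedding extends to a Lipschitz map on the cone, whence $n\le\nu$.

So $A/T$ spans a finite-dimensional rational vector space $\Q^n$. The function $t$ is homogeneous and subadditive on
$A$, and hence defines a seminorm on $\R^n$. This seminorm is at least $\epsilon$ on the nonzero elements of $A/T$.
Therefore $A/T$ is discrete in $\R^n$, and $A$ is finitely generated.

By a theorem of Mal'cev \cite[Chapter 2]{Seg83}, a solvable group whose abelian subgroups are all finitely generated
is polycyclic. Polycyclic subgroups of $G$ are virtually abelian.
\end{proof}

We turn to the following problems from the list of Lipschutz and Miller~\cite{LM71}.
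\begin{itemize}
\item The root problem: for $g\in G$ and $n\ge1$, is $g=h^n$ for some $h$?
\item The power problem: for $g,h\in G$, is $g=h^n$ for some $n\in\Z$?
\item The proper power problem: for $g\in G$, is $g=h^n$ for some $h$ and some $n\ge2$?
\end{itemize}
Their conjugacy versions ask instead that $g$ be conjugate to $h^n$. When a solution exists, it can be found by search.

\begin{thm}
The root problem, the power problem, the proper power problem and their conjugacy versions are solvable in $G$.
\end{thm}

\begin{proof}
The word and conjugacy problems are solvable. Since torsion elements have bounded order, the order of an element can
be computed.

If $h^n$ is conjugate to $g$ and $n\ge1$, then $t(h)\le|g|$. By Theorem~\ref{thm:main},
$\ell(h)\le\max\{v_0,|g|^2\}$. So for the root problem it suffices to test, for each $h$ in this ball, whether $h^n$
is conjugate to $g$.

If $h$ has infinite order and $h^n$ is conjugate to $g$, then $|n|\le|g|/\epsilon$. If $h$ has finite order, it has
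only finitely many powers. In both cases the power problem and its conjugacy version reduce to finitely many tests.

Finally, an element of finite order is always a proper power. For $g$ of infinite order, it suffices to solve the root
problem for $2\le n\le|g|/\epsilon$. The root and proper power problems have the same answers as their conjugacy versions.
\end{proof}

\begin{cor}
Let $G$ be a biautomatic group that acts properly on a finite-dimensional contractible complex. Then $G$ is strongly
translation discrete, its solvable subgroups are finitely generated and virtually abelian, and its root, power and
proper power problems are solvable.
\end{cor}

\begin{proof}
The group is semihyperbolic and has finite rational cohomological dimension. So it has finite rank by
Lemma~\ref{lem:rank}.
\end{proof}

\begin{thebibliography}{MMMM}

\bibitem[AHPZ]{AHPZ}
C.~Abbott, M.~Hagen, H.~Petyt, A.~Zalloum,
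Uniform undistortion from barycentres, and applications to hierarchically hyperbolic groups,
preprint, 2023.

\bibitem[AB95]{AB95}
J.M.~Alonso, M.R.~Bridson,
Semihyperbolic groups,
Proc. London Math. Soc. (3) 70 (1995) 56--114.

\bibitem[BB79]{BB79}
E.G.~Bajm\'oczy, I.~B\'ar\'any,
On a common generalization of Borsuk's and Radon's theorem,
Acta Math. Acad. Sci. Hungar. 34 (1979) 347--350.

\bibitem[Bes99]{Bes99}
M.~Bestvina,
Non-positively curved aspects of Artin groups of finite type,
Geom. Topol. 3 (1999) 269--302.

\bibitem[BH99]{BH99}
M.R.~Bridson, A.~Haefliger,
Metric spaces of non-positive curvature,
Springer, Berlin, 1999.

\bibitem[Con00]{Con00}
G.R.~Conner,
Discreteness properties of translation numbers in solvable groups,
J. Group Theory 3 (2000) 77--94.

\bibitem[Dol83]{Dol83}
A.~Dold,
Simple proofs of some Borsuk--Ulam results,
Contemp. Math. 19 (1983) 65--69.

\bibitem[Dor85]{Dor85}
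J.R.~Dorronsoro,
A characterization of potential spaces,
Proc. Amer. Math. Soc. 95 (1985) 21--31.

\bibitem[Fed69]{Fed69}
H.~Federer,
Geometric measure theory,
Springer, New York, 1969.

\bibitem[GS91]{GS91}
S.~Gersten, H.~Short,
Rational subgroups of biautomatic groups,
Ann. of Math. 134 (1991) 125--158.

\bibitem[Gro87]{Gro87}
M.~Gromov,
Hyperbolic groups,
in: Essays in group theory, Springer, New York, 1987, pp.~75--263.

\bibitem[Hae]{Hae}
T.~Haettel,
Automorphisms and subdivisions of Helly graphs,
preprint, 2023.

\bibitem[HW41]{HW41}
W.~Hurewicz, H.~Wallman,
Dimension theory,
Princeton University Press, 1941.

\bibitem[Kap97]{Kap97}
I.~Kapovich,
Small cancellation groups and translation numbers,
Trans. Amer. Math. Soc. 349 (1997) 1851--1875.

\bibitem[KL20]{KL20}
B.~Kleiner, U.~Lang,
Higher rank hyperbolicity,
Invent. Math. 221 (2020) 597--664.

\bibitem[LL07]{LL07}
E.-K.~Lee, S.J.~Lee,
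Translation numbers in a Garside group are rational with uniformly bounded denominators,
J. Pure Appl. Algebra 211 (2007) 732--743.

\bibitem[Lee07]{Lee07}
S.J.~Lee,
Garside groups are strongly translation discrete,
J. Algebra 309 (2007) 594--609.

\bibitem[LM71]{LM71}
S.~Lipschutz, C.F.~Miller III,
Groups with certain solvable and unsolvable decision problems,
Comm. Pure Appl. Math. 24 (1971) 7--15.

\bibitem[Seg83]{Seg83}
D.~Segal,
Polycyclic groups,
Cambridge University Press, 1983.

\bibitem[Wen11]{Wen11}
S.~Wenger,
The asymptotic rank of metric spaces,
Comment. Math. Helv. 86 (2011) 247--275.

\end{thebibliography}
\end{document}
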